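\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amsthm,amsfonts}
\usepackage{cite}
\usepackage{mathptmx,times}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{\bf Remark}

\begin{document}

\title{\bf Cantor spectra of Laplacians on coverings of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Laplacian on normal coverings of closed Riemannian manifolds.
Its spectrum is known to have band structure when the covering group has the
Kadison property, and we show that band structure fails in general.
We construct a closed manifold such that, in a certain interval, the spectrum of
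the Laplacian on the universal covering is a Cantor set of zero Hausdorff dimension
and is purely singular continuous. The proof reduces the problem to a discrete magnetic
Laplacian with a growing potential. We also find a periodic elliptic operator
on a line bundle whose entire spectrum has these properties.
\end{abstract}

\section{Introduction}

Normal coverings $X\to M$ of closed Riemannian manifolds are the natural setting for
periodic operators whose symmetry group $G$ need not be a lattice of translations,
see e.g.~\cite{KOS,Ku}. If $G$ is abelian, the spectrum of the Laplacian on $X$ has
\emph{band structure}: a bounded interval meets only finitely many of its connected
components. Floquet theory also excludes singular continuous spectrum in this case.

For other groups the question was taken up by Sunada~\cite{Su} and by Br\"uning and
Sunada~\cite{BS}. They proved band structure for periodic elliptic operators, including
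operators on vector bundles, when $G$ has the Kadison property. This means that the traces of
non-zero projections over the reduced $C^*$-algebra of $G$ are bounded away from zero.
These works leave open whether any assumption on $G$ is needed, and in particular whether the
Laplacian on a covering can have Cantor spectrum, cf.~\cite{LP}.
It is known that coverings can carry eigenvalues~\cite{KOS} and any finite number of
gaps~\cite{Po,LP}. Periodic operators with rough coefficients can even have infinitely many
gaps~\cite{AGQ}, but these escape to infinity, so that band structure persists.
The known Cantor spectra of differential operators come from a loss of exact periodicity,
for example from an irrational magnetic flux~\cite{HS} or an aperiodic geometry~\cite{BSo}.

More is known for discrete operators. The lamplighter group and Baumslag's finitely
presented extension of it produce unexpected spectral measures~\cite{GZ,GLSZ}, including
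singular continuous ones~\cite{GV}, and the lamplighter group has a Cayley graph with infinitely
many gaps~\cite{GS}. These examples do not pass directly to manifolds. The gaps
in~\cite{GS} come from an exact splitting into finite blocks, which unique continuation
rules out for a Laplacian on a connected manifold. Moreover, the lamplighter group is not the fundamental
group of a closed manifold. To our knowledge, no covering of a closed manifold was known on which
the Laplacian fails to have band structure or has singular continuous spectrum.

In the present paper we show that both phenomena occur, even on a universal covering.
We construct a smooth closed Riemannian manifold of dimension $7$, with metabelian fundamental group,
such that the spectrum of the Laplacian on its universal covering meets an open interval
in a Cantor set of zero Hausdorff dimension and is purely singular continuous there
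(theorem~\ref{thmain}). We also give a normal covering of a closed $4$-manifold and a flat line bundle
for which the \emph{whole} spectrum of the twisted Laplacian is of this kind (theorem~\ref{thall}).

The first ingredient is a reduction to a discrete operator, resembling the one in Pankrashkin's analysis of equilateral quantum graphs~\cite{Pa}.
There the Weyl function of a structure made of identical pieces is expressed through the
discrete magnetic Laplacian of the underlying graph. The local geometry is thereby separated from
the combinatorial and magnetic data, and a gap created in a single piece is a gap for all
fluxes at once. This uniformity is what we need, because the torsion subgroup of our group turns the
Laplacian into a continuum of magnetic operators with fluxes $0$ and $\pi$.
On a manifold the reduction is no longer exact, and we use a variational comparison
(section~\ref{sec-comp}), obtained by a conformal degeneration of the type introduced by
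Colin de Verdi\`ere~\cite{CdV}, see also~\cite{Po,LP}.
The second ingredient is a torus fibre with hyperbolic monodromy. As on Sol-manifolds~\cite{BDV},
each non-constant Fourier mode of the fibre feels an exponentially growing potential.
Its eigenvalues are then almost insensitive to distant fluxes, and they run through a Cantor set as the
fluxes vary. The reduction places this set inside a gap left by the constant mode.
It also shows that an eigenvalue distinguishes different flux configurations, which excludes point spectrum.

\section{Laplacians on torus bundles with identical cells}\label{sec-geo}

All Laplacians are non-negative. The eigenvalues of an operator $H$ with compact resolvent
are denoted by $\lambda_1(H)\le\lambda_2(H)\le\dots$, with multiplicities.
A Cantor set is a non-empty closed nowhere dense subset of $\RR$ without isolated points.

Let $A$ be the additive group of the ring $\FF_2[x,x^{-1},(1+x)^{-1}]$, and let
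$G=A\rtimes\ZZ^2$, where $t=(1,0)$ and $s=(0,1)$ act by multiplication with $x$ and $1+x$.
Write $a$ for the element $1\in A$ and $\bar g$ for the image of $g\in G$ in $\ZZ^2$.
The group $G$ is generated by $a,t,s$ and is finitely presented: it is the quotient of
Baumslag's group~\cite{Ba} by the relation $a^2=1$, see also~\cite{GLSZ}.
The infinite group $A$ is generated by the commuting involutions $a_v=vav^{-1}$, $v\in\ZZ^2$.
Let $\hat A$ be its compact dual group, with the Haar probability measure $\mu$.
A character $\omega\in\hat A$ is determined by the signs $\omega_v=\omega(a_v)$.

Take a totally real cubic field. By Dirichlet's unit theorem it contains multiplicatively independent
totally positive units $u_1,u_2$. The ring $\ZZ[u_1^{\pm1},u_2^{\pm1}]$ is a lattice of rank three, which we identify
with $\ZZ^3$ in such a way that $1$ becomes $e_1=(1,0,0)$. Multiplication with $u_1^iu_2^j$ defines
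$\rho(i,j)\in SL_3(\ZZ)$, and
\begin{equation}\label{eq-gen}
\text{the vectors $\rho(v)e_1$, $v\in\ZZ^2$, generate $\ZZ^3$.}
\end{equation}
The three real embeddings of the field diagonalize these matrices. Hence $\rho$ extends to a homomorphism
$\RR^2\to SL_3(\RR)$ with eigenvalues $e^{\kappa_1(w)}$, $e^{\kappa_2(w)}$, $e^{\kappa_3(w)}$, where the linear forms
$\kappa_i$ have sum zero and no common kernel. Put
\[
Q(\xi)=20\xi_1^2+100\xi_2^2+100\xi_3^2,\qquad U_m(w)=Q\big(\rho(w)^Tm\big),\quad m\in\ZZ^3,\ w\in\RR^2 .
\]
A non-zero rational linear form on the field is the trace form paired with a non-zero element.
So each $m\ne0$ has three non-zero components in the eigenbasis of $\rho^T$. Since $\max_i\kappa_i(w)\ge c|w|$, this gives
\begin{equation}\label{eq-grow}
U_m(w)\ge c_me^{c|w|}\quad\text{for } m\ne0,
\end{equation}
with $c,c_m>0$. It also shows that $\rho(v)^Tm\ne\pm m$ for $v\ne0$. With a constant $C$ independent of $m$ one has
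\begin{equation}\label{eq-slow}
e^{-C|w'|}U_m(w)\le U_m(w+w')\le e^{C|w'|}U_m(w).
\end{equation}
Let $m_0=(1,0,0)$ and $\OO=\{\pm\rho(v)^Tm_0:\,v\in\ZZ^2\}$. On non-zero lattice vectors, $Q$ equals $20$ at $\pm m_0$
and is at least $80$ elsewhere. Therefore, for $v\in\ZZ^2$,
\begin{equation}\label{eq-val}
U_{m_0}(0)=20,\qquad U_{m_0}(v)\ge80\ \text{ if } v\ne0,\qquad U_m(v)\ge 80\ \text{ if } m\notin\OO\cup\{0\}.
\end{equation}

We now construct the manifold. As $G$ is finitely presented, it is the fundamental group of a closed $4$-manifold.
Let $B$ be the connected sum of such a manifold with $S^2\times S^2$, and let $W\subset B$ be the latter summand,
which is simply connected and is bounded by a $3$-sphere. Denote by $\tilde B$ the universal covering of $B$
and fix a lift $W_0$ of $W$. Let $P\to W_0$ be a principal circle bundle with Chern number one on a sphere
$S^2\times\{\mathrm{pt}\}$. It is trivial near $\partial W_0$. We fix a trivialization there, and a connection on $P$ which is trivial near $\partial W_0$.

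Let $\TT^3=\RR^3/2\pi\ZZ^3$. Take the product of $\TT^3$ with the complement of the interiors of the sets $gW_0$ in $\tilde B$.
For each $g\in G$ attach to it a copy of $P\times\TT^2$ by the map
\[
(x,\theta)\mapsto\big(gx,\rho(\bar g)\theta\big),\qquad (x,\theta)\in\partial W_0\times\TT^3 .
\]
We let $\TT^3$ act on this copy through the automorphism $\rho(\bar g)^{-1}$.
The result is a principal $\TT^3$-bundle $X\to\tilde B$ with a connection, both trivial outside $GW_0$.
The group $G$ acts on $X$ freely and properly: it acts on the product part by the above formula, and it permutes the attached copies.
This action preserves the horizontal spaces and satisfies
\begin{equation}\label{eq-equi}
g(\theta\cdot p)=\big(\rho(\bar g)\theta\big)\cdot gp,\qquad \theta\in\TT^3,\ p\in X .
\end{equation}
The quotient $M=X/G$ is a closed $7$-manifold.

\begin{lemma}\label{lem-top}
The manifold $X$ is simply connected. Hence it is the universal covering of $M$, and $\pi_1(M)=G$.
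\end{lemma}

\begin{proof}
By the homotopy sequence of the bundle, $\pi_1(X)$ is the cokernel of the map
$\pi_2(\tilde B)\to\pi_1(\TT^3)=\ZZ^3$. This map sends the chosen sphere in $gW_0$ to $\pm\rho(\bar g)e_1$,
so it is surjective by~\eqref{eq-gen}.
\end{proof}

Next we define the metric. In $B\setminus W$ choose a closed ball $\Omega$, the \emph{cell}, and three disjoint
\emph{tubes} $[0,1]\times D$, where $D$ is a $3$-ball, attached to $\Omega$ along their end discs.
Fix a lift $\Omega_0$ of $\Omega$. The tubes are chosen so that their lifts join $g\Omega_0$ with $gt\Omega_0$, $gs\Omega_0$ and $ga\Omega_0$, respectively.
Fix a smooth reference metric on $B$ in which $\Omega$ has volume one and each tube is a Riemannian product $[0,1]\times D$ with $D$ of volume one.
Fix also a smooth map $\varphi:\tilde B\to\RR^2$ with $\varphi(gx)=\varphi(x)+\bar g$ and $\varphi=0$ on $\Omega_0$.

The metric on $X$ depends on two parameters, $\varepsilon\in(0,1)$ and $y\in\RR^2$.
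Let $h_*$ be equal to $1$ on $\Omega$, to $\varepsilon$ on the rest of the tubes, and to $\varepsilon^2$ elsewhere in $B$.
Choose a smooth function $h$ with $h_*\le h\le1$ such that the set $Z=\{h\ne h_*\}$ has reference volume at most $\varepsilon^8$.
On the horizontal spaces we use the reference metric multiplied by $\varepsilon^2h^2$, and we declare them orthogonal to the fibres.
On the fibre over $x$ we use the flat metric whose dual quadratic form is
\[
\xi\mapsto Q\big(\rho(\varphi(x)-y)^T\xi\big).
\]
By~\eqref{eq-equi} this smooth metric is $G$-invariant, so it descends to $M$. All fibres have the same volume, which does not depend on $y$.
The Laplacian of this metric in $L^2(X)$ will be denoted by $\Delta_X$.

The actions of $\TT^3$ and $A$ commute with each other and with $\Delta_X$. Their joint quotient is $Y=\tilde B/A$,
a $\ZZ^2$-covering of $B$, on which $\varphi$ is a proper Lipschitz map. The Fourier transform in $\TT^3\times A$ gives
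\begin{equation}\label{eq-dec}
\Delta_X\simeq\bigoplus_{m\in\ZZ^3}H_m,\qquad H_m=\int_{\hat A}^\oplus H_{m,\omega}\,d\mu(\omega).
\end{equation}
Here $H_{m,\omega}$ acts on the functions $f$ on $X$ with
$f(\theta\cdot\alpha p)=e^{i\langle m,\theta\rangle}\omega(\alpha)f(p)$ for $\theta\in\TT^3$, $\alpha\in A$.
These are the sections of a Hermitian line bundle over $Y$, and the horizontal derivative is a Hermitian connection $\nabla$ on it.
Up to a common constant factor, the norm and the quadratic form of $H_{m,\omega}$ are
\begin{equation}\label{eq-form}
\|f\|^2=\int_Yh^4|f|^2,\qquad
q(f)=\int_Y\Big(\varepsilon^{-2}h^2|\nabla f|^2+h^4\,U_m(\varphi-y)\,|f|^2\Big),
\end{equation}
where lengths and integrals are taken in the reference metric. Away from $GW_0$ we restrict $f$ to $\theta=0$ and
regard it as a function on $\tilde B$ with $f(\alpha x)=\omega(\alpha)f(x)$; there $\nabla$ is the usual gradient.

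By~\eqref{eq-equi}, composition with $g\in G$ intertwines $H_m$ and $H_{\rho(\bar g)^Tm}$. Complex conjugation intertwines $H_m$ and $H_{-m}$.
Thus all operators $H_m$ with $m\in\OO$ have the same spectrum and the same spectral type.

\section{Confining potentials and Agmon estimates}\label{sec-agm}

We will twice need the following general situation. Let $Y$ be a complete Riemannian manifold, possibly with smooth boundary,
let $\varphi:Y\to\RR^k$ be a proper Lipschitz map, and let $V$ be a continuous function with $V\ge ce^{c|\varphi|}$, $c>0$.
For each $\omega$ in a compact space $\Xi$ suppose given a Hermitian line bundle with a Hermitian connection, and a choice of the Dirichlet or the Neumann
condition on each boundary component. Let $H_\omega=\nabla^*\nabla+V$ be the corresponding operator and $q$ its form.
It has compact resolvent, as $V$ tends to infinity. We assume that
\begin{itemize}
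\item[(L)] for each $R\ge1$ the space $\Xi$ splits into at most $2^{CR^2}$ disjoint open sets, within each of which
the bundles, the connections and the boundary conditions are isomorphic over $\{|\varphi|<R\}$.
\end{itemize}

\begin{lemma}\label{lem-agm}
For each $j$ the function $\omega\mapsto\lambda_j(H_\omega)$ is continuous, and its range has zero Hausdorff dimension.
\end{lemma}

\begin{proof}
Fix $j$; the constants below do not depend on $\omega$. Using test sections supported in a fixed compact set, one sees from (L)
that $\lambda_j(H_\omega)$ is bounded. Let $\psi$ be a normalized eigenfunction with eigenvalue $\lambda\le\lambda_j(H_\omega)$.
For any bounded real Lipschitz function $\chi$ and any $f\in\mathop{\mathrm{dom}}H_\omega$ there holds
\begin{equation}\label{eq-ims}
q(\chi f)=\mathop{\mathrm{Re}}\langle H_\omega f,\chi^2f\rangle+\int|\nabla\chi|^2|f|^2 .
\end{equation}
Following Agmon~\cite{Ag}, take $f=\psi$ and $\chi=e^F$ with $F=\min(|\varphi|^3,N)$. Then
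\[
\int\big(V-\lambda-|\nabla F|^2\big)e^{2F}|\psi|^2\le0 .
\]
As $|\nabla F|^2\le C|\varphi|^4$, the bracket is bounded below, and it exceeds $1$ outside a compact set independent of $N$.
Letting $N\to\infty$ we obtain $\int e^{2|\varphi|^3}|\psi|^2\le C$.

Consequently, for every normalized $f$ in the span of the first $j$ eigenfunctions,
\[
\int_{|\varphi|\ge R-1}\big(|f|^2+|H_\omega f|^2\big)\le Ce^{-R^3}.
\]
Now use~\eqref{eq-ims} with a cut-off $\chi$ having a bounded gradient, equal to $1$ for $|\varphi|\le R-1$ and to $0$ for $|\varphi|\ge R-\frac12$. This gives
\[
q(\chi f)\le\lambda_j(H_\omega)+Ce^{-R^3},\qquad \|\chi f\|^2\ge1-Ce^{-R^3}.
\]
If $\omega'$ lies in the same set of the partition as $\omega$, the sections $\chi f$ are also test sections for $H_{\omega'}$.
By the min-max principle and by symmetry, $|\lambda_j(H_\omega)-\lambda_j(H_{\omega'})|\le Ce^{-R^3}$ for large $R$.
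So the function is continuous, and its range is covered by $2^{CR^2}$ intervals of length $Ce^{-R^3}$.
For each $d>0$ the quantity $2^{CR^2}e^{-dR^3}$ tends to zero.
\end{proof}

\begin{lemma}\label{lem-can}
Let $\mu$ be a probability measure on $\Xi$ with full support. Let $E:\Xi\to\RR$ be a continuous function whose range has zero Hausdorff dimension
and whose level sets are $\mu$-null. Then $E(\Xi)$ is a Cantor set, and multiplication with $E$ in $L^2(\Xi,\mu)$ has the purely singular continuous spectrum $E(\Xi)$.
\end{lemma}

\begin{proof}
The spectrum is the support of the measure $\nu=E_*\mu$, which is $E(\Xi)$, and all spectral measures are absolutely continuous with respect to $\nu$.
The measure $\nu$ has no atoms and is carried by a Lebesgue null set. An isolated point of its support would be an atom.
\end{proof}

Let us check that lemma~\ref{lem-agm} applies to the operators $H_{m,\omega}$, $\omega\in\hat A$, for fixed $\varepsilon$, $y$ and $m\ne0$.
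The potential grows as required by~\eqref{eq-grow}. To verify (L), take a compact set $F\subset\tilde B$ with $GF=\tilde B$.
Let $F_R$ be the union of the sets $vF$ over $v\in\ZZ^2$ with $|v|\le R+\max_F|\varphi|$, so that $AF_R\supset\{|\varphi|<R\}$.
Let $A_R$ be generated by those $\alpha\in A$ for which $\alpha F_R$ meets $F_R$.
Each such $\alpha$ has the form $v'gv^{-1}$, where $g$ lies in the finite set $\{g:gF\cap F\ne\emptyset\}$, $v$ is one of the above vectors, and $v'=v-\bar g$.
There are at most $CR^2$ of them, and hence $|A_R|\le2^{CR^2}$.
Partition $\hat A$ according to the restriction of a character to $A_R$.
If $\omega=\omega'$ on $A_R$, the function equal to $\omega(\alpha)\omega'(\alpha)$ on $\alpha F_R$ is well defined and locally constant on $AF_R$.
Multiplication with it is the required isomorphism.

\section{Discrete magnetic Laplacians and their ground states}\label{sec-disc}

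The cells of $Y$ are the images of $\Omega_v=v\Omega_0$, $v\in\ZZ^2$, and the tubes connect them according to the following graph $\Gamma$.
Its vertex set is $\ZZ^2$, and from each vertex $v$ there start three edges: one to $v+t$, one to $v+s$, and a loop.
Denote the initial and the terminal vertex of an edge $e$ by $\imath(e)$ and $\tau(e)$.
In $\tilde B$ the tube corresponding to the loop at $v$ joins $\Omega_v$ with $va\Omega_0=a_v\Omega_v$.
Accordingly, we define magnetic fluxes $\beta(e)\in\{0,\pi\}$ by $e^{i\beta(e)}=\omega_v$ for the loop at $v$, and $\beta(e)=0$ for all other edges.

Let $L_{m,\omega}$ be the operator in $l^2(\ZZ^2)$ with the form
\begin{equation}\label{eq-disc}
\ell(b)=\sum_e\big|b(\imath(e))-e^{i\beta(e)}b(\tau(e))\big|^2+\sum_vU_m(v-y)\,|b(v)|^2 .
\end{equation}
The first sum defines the discrete magnetic Laplacian of $\Gamma$. In it, the loop at $v$ contributes $0$ if $\omega_v=1$ and $4|b(v)|^2$ if $\omega_v=-1$.
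For $m=0$ the potential vanishes, so that
\begin{equation}\label{eq-12}
0\le L_{0,\omega}\le12 .
\end{equation}
For $m\ne0$ the resolvent is compact by~\eqref{eq-grow}.

\begin{lemma}\label{lem-disc}
\textup{(A)} Let $y=v\in\ZZ^2$. Then $\lambda_1(L_{m_0,\omega})$ belongs to $[23,24]$ if $\omega_v=1$, and to $[27,28]$ if $\omega_v=-1$.
Furthermore, $\lambda_2(L_{m_0,\omega})\ge80$, and $\lambda_1(L_{m,\omega})\ge80$ for $m\notin\OO\cup\{0\}$.

\textup{(B)} There are $\delta,\Lambda_0>0$ such that for all $y\in\RR^2$ and all $\omega$
\[
\lambda_1(L_{m_0,\omega})+\delta\le\lambda_2(L_{m_0,\omega})\le\Lambda_0 .
\]
\end{lemma}

\begin{proof}
(A) The last two bounds follow from~\eqref{eq-val}; for $\lambda_2$ one restricts the form to the vectors with $b(v)=0$.
Let $m=m_0$ and $d=24+|1-\omega_v|^2$. The unit vector at $v$ shows that $\lambda_1\le d$. On the other hand,
\begin{align*}
\ell(b)&\ge d|b(v)|^2-2|b(v)|\sum_{|u-v|=1}|b(u)|+80\sum_{u\ne v}|b(u)|^2\\
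&\ge(d-1)|b(v)|^2+76\sum_{u\ne v}|b(u)|^2,
\end{align*}
where we used $2|b(v)||b(u)|\le\frac14|b(v)|^2+4|b(u)|^2$. Hence $\lambda_1\ge d-1$.

(B) Allow arbitrary signs $(\omega_v)\in\{\pm1\}^{\ZZ^2}$ in~\eqref{eq-disc}. After a lattice translation we may assume that $y\in[0,1]^2$,
so the parameters range over a compact space. By~\eqref{eq-slow} and~\eqref{eq-grow}, a small change of $y$, or a change of the signs outside a large box,
multiplies the values of $\ell$ by factors uniformly close to $1$. So the eigenvalues are continuous in the parameters.
The off-diagonal entries of $L_{m_0,\omega}$ equal $-1$ for nearest neighbours and vanish otherwise.
By the Perron--Frobenius theorem $\lambda_1$ is always simple, and the claim follows by compactness.
\end{proof}

\section{Comparison of the continuous and the discrete spectra}\label{sec-comp}

For an equilateral quantum graph, the passage to the discrete Laplacian in~\cite{Pa} uses two maps.
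The map $\pi$ takes the values of a function at the vertices, and the map $\gamma$ extends given vertex values by solving the equation on each edge.
In our situation $\pi$ will take the mean values over the cells, and $\gamma$ will interpolate linearly along the tubes.

For $f$ in the form domain of $H_{m,\omega}$ put
\[
(\pi f)(v)=\int_{\Omega_v}f,\qquad v\in\ZZ^2 .
\]
To define $\gamma$, fix a compactly supported Lipschitz function $u$ on $\tilde B$ whose support does not meet $GW_0$.
We require that $u$ equal $1$ on $\Omega_0$, decrease linearly to $0$ along the six tubes attached to $\Omega_0$, and vanish on all other cells and tubes. Set
\[
(\gamma b)(x)=\sum_{v\in\ZZ^2}\sum_{\alpha\in A}b(v)\,\omega(\alpha)\,u\big((\alpha v)^{-1}x\big).
\]
The number of non-zero terms at each point is uniformly bounded. The function $\gamma b$ is a section of our line bundle for every $m$,
it equals $b(v)$ on $\Omega_v$, and it is linear along each tube. In particular, $\pi\gamma b=b$.

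\begin{lemma}\label{lem-red}
There is a constant $C$ such that, for all sufficiently small $\varepsilon$ and all $m$, $\omega$, $y$, the following holds.
For $b$ in the domain of $\ell$,
\begin{equation}\label{eq-up}
\|\gamma b\|\ge\|b\|,\qquad q(\gamma b)\le(1+C\varepsilon^2)\,\ell(b)+C\varepsilon^2\|b\|^2 .
\end{equation}
For $f$ in the domain of $q$,
\begin{equation}\label{eq-low}
\ell(\pi f)\le(1+\varepsilon)\,q(f),\qquad \|f\|^2\le(1+C\varepsilon^2)\|\pi f\|^2+C\varepsilon^2q(f).
\end{equation}
\end{lemma}

\begin{proof}
We denote the preimage of $Z$ in $Y$ again by $Z$. The coefficient $\varepsilon^{-2}h^2$ of the gradient term in~\eqref{eq-form} equals $\varepsilon^{-2}$ on the cells.
Outside $Z$ it equals $1$ on the tubes and $\varepsilon^2$ on the remaining part, and on $Z$ it lies between these values and $\varepsilon^{-2}$.
The weight $h^4$ equals $1$ on the cells and is at most $\varepsilon^4$ outside the cells and $Z$.
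On $\Omega_v$ the potential is constant and equals $U_m(v-y)$.

We begin with~\eqref{eq-up}. The cells contribute $\|b\|^2$ to $\|\gamma b\|^2$, and they contribute exactly the second sum in~\eqref{eq-disc} to $q(\gamma b)$.
The gradient term over the tubes outside $Z$ is at most the first sum in~\eqref{eq-disc}.
The rest of the gradient term is at most $C(\varepsilon^2+\varepsilon^{-2}\varepsilon^8)\|b\|^2$.
On the support of a term with index $v$ in $\gamma b$, the potential is at most $CU_m(v-y)$ by~\eqref{eq-slow}.
So the potential term outside the cells is at most $C(\varepsilon^4+\varepsilon^8)\ell(b)$. This proves~\eqref{eq-up}.

Now let $b=\pi f$. Consider an edge $e$ and the lift of its tube which starts at $\Omega_{\imath(e)}$.
Let $p$ and $p'$ be the mean values of $f$ over its two end discs. By the Cauchy--Schwarz inequality, $|p-p'|^2$ does not exceed the integral of $|\nabla f|^2$ over the tube.
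The trace and Poincar\'e inequalities on the cell give
\[
\big|p-b(\imath(e))\big|^2\le C\int_{\Omega_{\imath(e)}}|\nabla f|^2,\qquad
\big|p'-e^{i\beta(e)}b(\tau(e))\big|^2\le C\int_{\Omega_{\tau(e)}}|\nabla f|^2 .
\]
Each cell carries six end discs. Therefore the first sum in~\eqref{eq-disc} is at most
\[
(1+\varepsilon)\int_{\text{tubes}}|\nabla f|^2+C\varepsilon^{-1}\int_{\text{cells}}|\nabla f|^2 .
\]
For small $\varepsilon$ this is at most $1+\varepsilon$ times the gradient term of $q(f)$.
The second sum in~\eqref{eq-disc} is bounded by the potential term, since $|b(v)|^2\le\int_{\Omega_v}|f|^2$. This proves the first inequality in~\eqref{eq-low}.

The Poincar\'e inequality on the cell also gives
\begin{equation}\label{eq-cell}
\int_{\text{cells}}|f|^2\le\|b\|^2+C\int_{\text{cells}}|\nabla f|^2\le\|b\|^2+C\varepsilon^2q(f).
\end{equation}
Fix a compact connected smooth domain $K\subset Y$ which contains the cell at $0$ and whose $\ZZ^2$-translates cover $Y$.
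We apply the Sobolev and Poincar\'e inequalities in dimension four to the scalar function $|f|$. As $\big|\nabla|f|\big|\le|\nabla f|$, we get
\[
\Big(\int_K|f|^4\Big)^{1/2}\le C\int_K|\nabla f|^2+C\int_{\Omega_0}|f|^2,
\]
with a constant that does not depend on the line bundle.
The set $Z\cap K$ has volume at most $C\varepsilon^8$. By H\"older's inequality, the integral of $h^4|f|^2$ over the part of $K$ outside the cells is thus at most
$C\varepsilon^4$ times the left-hand side. Summing over the translates of $K$, we find
\[
\int_{Y\setminus\text{cells}}h^4|f|^2\le C\varepsilon^4\Big(\int_Y|\nabla f|^2+\int_{\text{cells}}|f|^2\Big)
\le C\varepsilon^2q(f)+C\varepsilon^4\int_{\text{cells}}|f|^2 .
\]
Together with~\eqref{eq-cell} this gives the second inequality in~\eqref{eq-low}.
\end{proof}

\begin{prop}\label{prop-comp}
Let $\Lambda,\eta>0$. If $\varepsilon$ is sufficiently small, then for all $y$ and $\omega$:

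\textup{(A)} the operator $H_{0,\omega}$ has no spectrum in $(13,100)$;

\textup{(B)} for all $m\ne0$ and all $j$,
\[
\big|\min\{\lambda_j(H_{m,\omega}),\Lambda\}-\min\{\lambda_j(L_{m,\omega}),\Lambda\}\big|\le\eta .
\]
\end{prop}

\begin{proof}
(A) Let $f\in\mathop{\mathrm{dom}}H_{0,\omega}$, and write $f=f_1+f_2$ with $f_1=\gamma\pi f$, so that $\pi f_2=0$.
For small $\varepsilon$ we have $q(f_1)\le13\|f_1\|^2$ by~\eqref{eq-12} and~\eqref{eq-up}, and $q(f_2)\ge100\|f_2\|^2$ by~\eqref{eq-low}.
For $z\in(13,100)$ it follows that
\begin{align*}
\mathop{\mathrm{Re}}\big\langle(H_{0,\omega}-z)f,f_2-f_1\big\rangle
&=\big(q(f_2)-z\|f_2\|^2\big)-\big(q(f_1)-z\|f_1\|^2\big)\\
&\ge(100-z)\|f_2\|^2+(z-13)\|f_1\|^2 .
\end{align*}
Hence $\|(H_{0,\omega}-z)f\|\ge c_z\|f\|$ with $c_z>0$, and $z$ is not in the spectrum.

(B) We omit the indices $m,\omega$. Applying $\gamma$ to the span of the first $j$ eigenvectors of $L$, we obtain from~\eqref{eq-up}
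\[
\lambda_j(H)\le(1+C\varepsilon^2)\lambda_j(L)+C\varepsilon^2 .
\]
Conversely, suppose that $\lambda_j(H)\le\Lambda$. On the span of the first $j$ eigenfunctions of $H$, the inequalities~\eqref{eq-low} give
$(1+C\varepsilon^2)\|\pi f\|^2\ge(1-C\varepsilon^2\Lambda)\|f\|^2$. So $\pi$ is injective there for small $\varepsilon$, and
\[
\lambda_j(L)\le\frac{(1+\varepsilon)(1+C\varepsilon^2)}{1-C\varepsilon^2\Lambda}\,\lambda_j(H).
\]
The two estimates imply the claim.
\end{proof}

\section{Cantor spectra}

We can now prove the main result.

\begin{theorem}\label{thmain}
There is a smooth Riemannian metric on the closed $7$-manifold $M$ such that the Laplacian $\Delta_X$ on the universal covering $X$ has the following properties.

\textup{(A)} The set $\sigma(\Delta_X)\cap(15,75)$ is a Cantor set of zero Hausdorff dimension, contained in $(22,29)$.
In particular, $\Delta_X$ has infinitely many gaps in a bounded interval, and its spectrum does not have band structure.

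\textup{(B)} The spectrum of $\Delta_X$ in $(15,75)$ is purely singular continuous.
\end{theorem}

\begin{proof}
Take $\delta$ and $\Lambda_0$ from lemma~\ref{lem-disc}. Fix $\varepsilon$ so that proposition~\ref{prop-comp} holds with
$\Lambda=\Lambda_0+100$ and $\eta=\min\{\delta/3,1/4\}$. It remains to choose $y$. Put
\[
E(y,\omega)=\lambda_1(H_{m_0,\omega}).
\]
The first two eigenvalues of $H_{m_0,\omega}$ differ from those of $L_{m_0,\omega}$ by at most $\eta$.
By lemma~\ref{lem-disc}(B), the eigenvalue $E(y,\omega)$ is therefore simple for all $y\in\RR^2$ and all $\omega$.

For fixed $\omega$, the Hilbert space and the form domain do not depend on $y$.
The potential $U_{m_0}(\varphi-y)$ is a linear combination of the exponentials $e^{-\kappa_i(y)-\kappa_j(y)}$, whose coefficients are functions on $Y$ bounded by $CU_{m_0}(\varphi)$.
So the forms constitute an analytic family, and the simple eigenvalue $E(y,\omega)$ is a real analytic function of $y\in\RR^2$, see chapter~VII, \S4 in~\cite{Ka}.
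By lemma~\ref{lem-agm} it is continuous in $\omega$. In particular, $E$ is jointly measurable.

Let $\omega\ne\omega'$, and choose $v\in\ZZ^2$ with $\omega_v\ne\omega'_v$. By lemma~\ref{lem-disc}(A), one of the numbers $E(v,\omega)$, $E(v,\omega')$
is at most $24+\frac14$, while the other is at least $27-\frac14$. The analytic function $y\mapsto E(y,\omega)-E(y,\omega')$ thus does not vanish identically,
and its zero set has Lebesgue measure zero. Since $A$ is infinite, the diagonal of $\hat A\times\hat A$ is a null set. By Fubini's theorem, for almost every $y$,
\begin{equation}\label{eq-fub}
(\mu\times\mu)\big\{(\omega,\omega'):\,E(y,\omega)=E(y,\omega')\big\}=0 .
\end{equation}
For such $y$ all level sets of $E(y,\cdot)$ are $\mu$-null.

Fix $y$ satisfying~\eqref{eq-fub} and so small that $e^{C|y|}\le1.01$, with $C$ from~\eqref{eq-slow}.
The eigenvalues of $L_{m,\omega}$ then differ from their values at $y=0$ by a factor between $1/1.01$ and $1.01$.
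Lemma~\ref{lem-disc}(A) and proposition~\ref{prop-comp}(B) show that, for all $\omega$,
\[
22<E(y,\omega)<29,\qquad \lambda_2(H_{m_0,\omega})>78,\qquad \lambda_1(H_{m,\omega})>78\ \text{ for } m\notin\OO\cup\{0\}.
\]
By proposition~\ref{prop-comp}(A), the operator $H_0$ has no spectrum in $(13,100)$.
Hence only the terms with $m\in\OO$ in~\eqref{eq-dec} have spectrum in $(15,75)$, and they all have the same spectrum and spectral type as $H_{m_0}$.
The part of $H_{m_0}$ in this interval acts in the direct integral of the one-dimensional ground state spaces.
It is therefore unitarily equivalent to multiplication with $E(y,\cdot)$ in $L^2(\hat A,\mu)$.
Both assertions now follow from lemmas~\ref{lem-agm} and~\ref{lem-can}.
\end{proof}

\begin{rem}
The group $G$ contains subgroups of order $2^n$ for every $n$. Averaging over them gives projections of trace $2^{-n}$, so $G$ does not have the Kadison property,
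in agreement with~\cite{Su,BS}. The theorem shows that this property cannot be replaced by amenability, or even by the assumption that the group is metabelian and finitely presented.
\end{rem}

\begin{rem}
The numerical values play no role, as the metric can be rescaled. The parameter $y$ comes from Fubini's theorem and is not explicit,
and we have not tried to minimize the dimension. The theorem is local in the energy, because the functions constant along the fibres feel no confining potential.
We do not know whether the entire spectrum of the scalar Laplacian on a covering can be a Cantor set.
\end{rem}

For operators on line bundles, which belong to the class considered in~\cite{BS}, the constant mode can be removed altogether.
We show this for a simpler covering, which is not simply connected. The letters $Y$, $A$, $G$, $\rho$, $\varphi$, $X$, $M$ will now denote the analogous new objects.

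Let $\Sigma$ be a two-dimensional torus with an open disc removed, equipped with a metric that is a product near the boundary.
Let $Y$ be the infinite cyclic covering of $\Sigma$ which is a cylinder with holes. Denote its boundary circles by $S_n$, $n\in\ZZ$, and its deck generator by $T$, with $TS_n=S_{n+1}$.
Choose a smooth function $\varphi:Y\to\RR$ with $\varphi(Tx)=\varphi(x)+1$ and $\varphi=n$ near $S_n$.
Let $A=\bigoplus_{n\in\ZZ}\ZZ/2\ZZ$, with generators $a_n$. Identifying $(x,\alpha)$ with $(x,\alpha+a_n)$ for $x\in S_n$,
we turn $Y\times A$ into a connected smooth Riemannian surface $\hat Y$ without boundary.
The lamplighter group $A\rtimes\ZZ$ acts on $\hat Y$ by isometries, and only the elements $a_n$ have fixed points, apart from the identity.
Let $G$ be the subgroup of index two in which the lamp configuration has an even number of non-zero entries. It acts freely and with compact quotient. Put
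\[
\rho=\begin{pmatrix}3&2\\4&3\end{pmatrix},\qquad X=\hat Y\times\TT^2,\qquad \TT^2=\RR^2/2\pi\ZZ^2,
\]
and add the fibre metric $|\rho^{-\varphi(x)}d\theta|^2$ to the metric of $\hat Y$.
Real powers of $\rho$ make sense, as its eigenvalues are $3\pm2\sqrt2$.
Let $A$ act trivially on $\TT^2$, and let $T$ act by $\rho$. Then $M=X/G$ is a closed Riemannian $4$-manifold.
The matrix $\rho$ is congruent to the identity modulo $2$. Hence the condition
\[
f(x,\theta+2\pi k)=(-1)^{k_1}f(x,\theta),\qquad k\in\ZZ^2,
\]
on functions on $\hat Y\times\RR^2$ is $G$-invariant, and it defines the lift to $X$ of a flat line bundle over $M$.
Let $\Delta'$ be the Laplacian on the square integrable sections of this lift.

\begin{theorem}\label{thall}
The whole spectrum of the $G$-periodic elliptic operator $\Delta'$ is an unbounded Cantor set of zero Hausdorff dimension, and it is purely singular continuous.
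\end{theorem}

\begin{proof}
The Fourier transform in $\theta$ and in $A$ gives a decomposition of the form~\eqref{eq-dec}, with $m\in\ZZ^2+(\frac12,0)$ and $\omega\in\hat A=\{\pm1\}^\ZZ$.
Here $H_{m,\omega}$ is the scalar operator $\Delta_Y+V_m$ with $V_m=|(\rho^T)^{\varphi}m|^2$.
The boundary condition on $S_n$ is the Neumann one if $\omega_n=1$ and the Dirichlet one if $\omega_n=-1$.
The vector $m$ is rational and non-zero, while the eigenvectors of $\rho^T$ have irrational slopes. So $V_m\ge c_me^{c|\varphi|}$.
Condition (L) is obtained by fixing the signs $\omega_n$ with $|n|\le R$. Thus lemma~\ref{lem-agm} applies to each function $E_{m,j}(\omega)=\lambda_j(H_{m,\omega})$.

We claim that $E_{m,j}$ increases strictly when one sign $\omega_n$ is changed from $1$ to $-1$. Call the new configuration $\omega'$.
The form domain decreases, so $E_{m,j}(\omega')\ge E_{m,j}(\omega)$. Suppose that both numbers equal $\lambda$.
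The span of the first $j$ eigenfunctions of $H_{m,\omega'}$ contains some $f\ne0$ orthogonal to the first $j-1$ eigenfunctions of $H_{m,\omega}$.
Its Rayleigh quotient is both at most and at least $\lambda$, so $f$ is an eigenfunction of $H_{m,\omega}$.
Then $f$ and its normal derivative both vanish on $S_n$. By unique continuation~\cite{Ar} we get $f=0$, which is a contradiction.

Now fix all signs except $N$ of them. By the claim, a level set of $E_{m,j}$ meets the resulting cube $\{\pm1\}^N$ in an antichain.
Sperner's theorem says that an antichain has at most $\binom{N}{\lfloor N/2\rfloor}$ elements; it is used in a similar way for the Anderson--Bernoulli model in~\cite{BK}.
So each level set has measure at most $2^{-N}\binom{N}{\lfloor N/2\rfloor}$ for every $N$, and is null.
The operator $\Delta'$ is unitarily equivalent to the direct sum of the operators of multiplication with $E_{m,j}$.
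By lemma~\ref{lem-can} it has purely singular continuous spectrum, and each range $K_{m,j}=E_{m,j}(\hat A)$ is a Cantor set of zero dimension.

It remains to see that the union of these sets is locally finite. The deck transformation $T$ shows that $K_{m,j}$ depends only on $j$ and on the $\rho^T$-orbit of $m$.
If $K_{m,j}$ meets $[0,\Lambda]$, then $\inf V_m\le\Lambda$, so the orbit of $m$ contains a vector of squared length at most $C\Lambda$.
This leaves finitely many orbits. For each of them only finitely many $j$ can occur, because $E_{m,j}$ is bounded below by
the $j$-th eigenvalue of the problem with Neumann conditions on all circles. Hence the spectrum is a locally finite union of Cantor sets of zero dimension,
and it is unbounded since $\Delta'$ is.
\end{proof}

The same proof, with $m\in\ZZ^2\setminus\{0\}$, applies to the scalar Laplacian on this $4$-dimensional covering.
It shows that its spectrum is purely singular continuous on the orthogonal complement of the functions that are constant along the fibres.

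\begin{thebibliography}{99}

\bibitem{Ag} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton Univ. Press, 1982.

\bibitem{AGQ} H.~Ammari, Y.~Gao, J.~Qiu, The Maxwell Bethe--Sommerfeld problem I: Thin-layer induction and results for planar TE modes, arXiv:2611.20188.

\bibitem{Ar} N.~Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, J. Math. Pures Appl. {\bf 36} (1957) 235--249.

\bibitem{BSo} R.~Band, G.~Sofer, Zero measure Cantor spectrum for aperiodic metric tiling graphs, arXiv:2610.02650.

\bibitem{Ba} G.~Baumslag, A finitely presented metabelian group with a free abelian derived group of infinite rank, Proc. Amer. Math. Soc. {\bf 35} (1972) 61--62.

\bibitem{BDV} A.~V.~Bolsinov, H.~R.~Dullin, A.~P.~Veselov, Spectra of Sol-manifolds: arithmetic and quantum monodromy, Commun. Math. Phys. {\bf 264} (2006) 583--611.

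\bibitem{BK} J.~Bourgain, C.~E.~Kenig, On localization in the continuous Anderson--Bernoulli model in higher dimension, Invent. Math. {\bf 161} (2005) 389--426.

\bibitem{BS} J.~Br\"uning, T.~Sunada, On the spectrum of periodic elliptic operators, Nagoya Math. J. {\bf 126} (1992) 159--171.

\bibitem{CdV} Y.~Colin de Verdi\`ere, Sur la multiplicit\'e de la premi\`ere valeur propre non nulle du Laplacien, Comment. Math. Helv. {\bf 61} (1986) 254--270.

\bibitem{GV} \L.~Grabowski, B.~Vir\'ag, Random walks on lamplighter groups and random Schr\"odinger operators, manuscript.

\bibitem{GLSZ} R.~I.~Grigorchuk, P.~Linnell, T.~Schick, A.~\.Zuk, On a question of Atiyah, C. R. Acad. Sci. Paris S\'er. I {\bf 331} (2000) 663--668.

\bibitem{GS} R.~Grigorchuk, B.~Simanek, Spectra of Cayley graphs of the lamplighter group and random Schr\"odinger operators, Trans. Amer. Math. Soc. {\bf 374} (2021) 2421--2445.

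\bibitem{GZ} R.~I.~Grigorchuk, A.~\.Zuk, The lamplighter group as a group generated by a 2-state automaton, and its spectrum, Geom. Dedicata {\bf 87} (2001) 209--244.

\bibitem{HS} B.~Helffer, J.~Sj\"ostrand, Semi-classical analysis for Harper's equation III: Cantor structure of the spectrum, M\'em. Soc. Math. France {\bf 39} (1989).

\bibitem{Ka} T.~Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{KOS} T.~Kobayashi, K.~Ono, T.~Sunada, Periodic Schr\"odinger operators on a manifold, Forum Math. {\bf 1} (1989) 69--79.

\bibitem{Ku} P.~Kuchment, An overview of periodic elliptic operators, Bull. Amer. Math. Soc. {\bf 53} (2016) 343--414.

\bibitem{LP} F.~Lled\'o, O.~Post, Existence of spectral gaps, covering manifolds and residually finite groups, Rev. Math. Phys. {\bf 20} (2008) 199--231.

\bibitem{Pa} K.~Pankrashkin, Spectra of Schr\"odinger operators on equilateral quantum graphs, Lett. Math. Phys. {\bf 77} (2006) 139--154.

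\bibitem{Po} O.~Post, Periodic manifolds with spectral gaps, J. Differential Equations {\bf 187} (2003) 23--45.

\bibitem{Su} T.~Sunada, Group $C^*$-algebras and the spectrum of a periodic Schr\"odinger operator on a manifold, Canad. J. Math. {\bf 44} (1992) 180--193.

\end{thebibliography}

\end{document}
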